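\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Hub}{\operatorname{Hub}}

\begin{document}
\title{Tree covers of size $\eps^{-1-o(1)}$ for planar metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tree cover of stretch $1+\eps$ for a metric space is a family of trees such that no tree shortens a distance and every distance is reproduced up to a factor $1+\eps$ by some tree. Chang, Conroy, Le, Milenkovi\'c, Solomon and Than proved that $O(\eps^{-3}\log(1/\eps))$ trees suffice for every edge-weighted planar graph, and left the true dependence on $\eps$ open. We show that $\eps^{-1-o(1)}$ trees always suffice and that $\Omega(\eps^{-1})$ trees may be needed. We also show that graphs of treewidth $t$ may need $\Omega_t(\eps^{-(t-1)})$ trees, so the upper bound fails already for $K_5$-minor-free graphs.
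\end{abstract}

\section{Introduction}
How many trees does it take to record all distances of a planar graph with a small relative error? To state the problem, let $(X,d)$ be a finite metric space. A tree $T$ with nonnegative edge lengths \emph{dominates} $X$ if $X\subset V(T)$ and $d_T(u,v)\ge d(u,v)$ for all $u,v\in X$. The vertices of $T$ outside $X$ are \emph{Steiner points}. As in \cite{CCL23}, they need not come from any ambient space. A \emph{tree cover of stretch $\alpha$} is a family of dominating trees such that every pair $u,v\in X$ has $d_T(u,v)\le\alpha d(u,v)$ in one of them. Its \emph{size} is the number of trees. A tree cover reduces routing and distance queries to the same tasks on trees, at a cost proportional to its size.

Two regimes have received most of the attention. In the first, the number of trees is very small. Bikeev, Kupavskii and Turevskii \cite{BKT} and Le, Milenkovi\'c, Solomon and Zhang \cite{LMSZ} showed that two trees give constant stretch for the Euclidean plane. Three trees do so for planar and minor-free graphs \cite{LPTT}. For general $n$-point metrics and fixed $k$, the best stretch with $k$ trees is $n^{\Theta(1/k^2)}$ \cite{CHTX,PPT}.

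In the second regime the stretch is $1+\eps$. For Euclidean space of fixed dimension, the Dumbbell theorem \cite{ADM} bounds the size in terms of $\eps$ alone, and the optimal exponent of $\eps$ was found in \cite{CCL24e}. Less is known for planar graphs. Gupta, Kumar and Rastogi \cite{GKR} obtained stretch $3$ with $O(\log n)$ trees, and Bartal, Fandina and Neiman \cite{BFN} obtained stretch $1+\eps$ with $O(\eps^{-2}\log^2n)$ trees. Chang, Conroy, Le, Milenkovi\'c, Solomon and Than \cite{CCL23} removed the dependence on $n$, using $O(\eps^{-3}\log(1/\eps))$ trees. They later obtained a bound independent of $n$ for all minor-free graphs \cite{CCL24m}. The following question was raised in \cite{CCL23}.
\begin{quote}
How does the size of an optimal tree cover of stretch $1+\eps$ for planar graphs depend on $\eps$?
\end{quote}
We determine the exponent.

\begin{theorem}\label{thm1}
For $0<\eps<1/10$, the shortest path metric of every connected edge-weighted planar graph has a tree cover of stretch $1+\eps$ and size
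\[
\eps^{-1}\cdot 2^{O\left(\sqrt{\log(1/\eps)\log\log(1/\eps)}\right)}=\eps^{-1-o(1)}.
\]
\end{theorem}

\begin{theorem}\label{thm2}
For all integers $r,t\ge1$ there is a connected unweighted graph of treewidth at most $t$ for which every tree cover of stretch less than $1+\frac1{2r}$ has size at least $\binom{r+t}{t}/(4r+5)$.
\end{theorem}

Graphs of treewidth $2$ are planar. Hence planar graphs may need $\Omega(1/\eps)$ trees, and Theorem~\ref{thm1} is optimal up to its subpolynomial factor. We do not know whether that factor can be removed. Theorem~\ref{thm2} also shows that $K_h$-minor-free graphs may need $\Omega_h(\eps^{-(h-3)})$ trees. Thus the exponent must grow with the excluded minor, whereas for constant stretch the number of trees does not \cite{LPTT}.

Theorem~\ref{thm1} can replace the cubic bound wherever the cover is used as a black box. For example, the distance oracle of \cite{CCL23} now has space $n\eps^{-1-o(1)}$ and query time $\eps^{-1-o(1)}$. We do not analyze the construction time.

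At a single scale, the construction of \cite{CCL23} serves each pair by a path through the root of a tree. Such a construction needs $\Omega(\eps^{-2})$ forests (see the remark in Section~\ref{seclb}). We therefore build deep trees, in which one vertex is served at many levels. Their edge lengths are differences of a potential, so errors do not add up from level to level.

In Section~\ref{secmain} we deduce Theorem~\ref{thm1} from a statement about paths that pass close to one face. That statement is proved in Section~\ref{secface}, and Theorem~\ref{thm2} in Section~\ref{seclb}.

\section{Proof of Theorem~\ref{thm1}}\label{secmain}
We first handle distances up to $r$ with constant additive error. Fix $r\ge16$ and put $\ell=\log_2r$. Graphs are finite and have nonnegative edge lengths. All implicit constants are absolute, and $C_0$ is a sufficiently large absolute constant.

A \emph{forest for $G$} is an edge-weighted forest $T$ on some vertices of $G$ and some Steiner points, with two properties. Its components have diameter at most $C_0r$, and $d_T(u,v)\ge\min\{d_G(u,v),r\}$ for all vertices $u,v$ of $G$ in $T$. The forest \emph{serves} $u,v$ if $d_T(u,v)\le d_G(u,v)+C_0$. We may \emph{restrict} a forest to a set of vertices by turning the other vertices into Steiner points. Forests restricted to disjoint sets may be \emph{united} into one.

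Let $f(s)$ be the least number such that, for every planar $G$ and every vertex $\rho$, some $f(s)$ forests serve all pairs joined by a shortest path of length at most $r$ that has a vertex within distance $s$ of $\rho$. A star centered at $\rho$ shows that $f(4)=1$. The main work goes into the next theorem.

\begin{theorem}\label{thm3}
Let $2\le s'\le s\le r$. Let $H$ be a connected planar graph of diameter at most $14r$, and let $F\ne\emptyset$ be a set of vertices on one face of some drawing of $H$. Put $a(v)=d(v,F)$. Call a pair $u,v$ a \emph{demand} if
\begin{enumerate}
\item[(i)] $d(u,v)\le\min\{r,\ a(u)+a(v)+2s\}$, and
\item[(ii)] some shortest $u$--$v$ path contains a vertex $t$ with $a(t)\le s'$.
\end{enumerate}
Then all demands can be served by $O(s\ell^5+\ell^2f(2s'))$ forests for $H$.
\end{theorem}

We claim that this implies, for $2\le s'\le s\le r$,
\begin{equation}\label{eqrec}
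f(s)\le C\,\frac s{s'}\,\big(s\ell^5+\ell^2f(2s')\big).
\end{equation}
Take $G$ and $\rho$, where we may assume $G$ is connected, and call $d_G(\rho,v)$ the depth of $v$. Let $P$ be a shortest $u$--$v$ path as in the definition of $f(s)$, and let $t$ be its vertex of least depth. This depth lies in $[js',(j+1)s')$ for an integer $0\le j\le s/s'$. We treat each $j$ separately. For $j=0$ we use $f(2s')$ forests.

Let $j\ge1$. Subdivide the edges of a shortest path tree from $\rho$ at depth $js'$. Let $G'$ be the subgraph induced by the vertices of depth at least $js'$. Let $F'$ consist of the vertices of depth exactly $js'$ that have a neighbor of smaller depth. Then $G'$ contains $P$, as well as a path $Q$ of length at most $s'$ from $t$ to $F'$. The deleted vertices form a connected set, so $G'$ stays planar after adding a vertex adjacent to all of $F'$.

It remains to bound the diameter. In each component of $G'$ fix a vertex $\rho'$ and put
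\[
V_i=\{v:\ 3ri\le d_{G'}(\rho',v)<3ri+6r\},\qquad i\ge0.
\]
Each $P\cup Q$ lies in some $V_i$. Form $H_i$ from the component by deleting the vertices beyond $V_i$. If $i\ge1$, also contract the vertices at distance less than $3ri$ from $\rho'$ to a single vertex, and give its edges length $r$. Then $H_i$ has diameter at most $14r$, and $F=F'\cap V_i$ lies on one face. On $V_i$ we have $d_{H_i}\ge\min\{d_G,r\}$.

If $P\cup Q$ lies in $V_i$, then $P$ is a shortest path of $H_i$. Going through $\rho$ gives $d_G(u,v)\le d_G(u,F')+d_G(v,F')+2s$, so $u,v$ is a demand in $H_i$. Apply Theorem~\ref{thm3} to every $H_i$ with $F\neq\emptyset$ and restrict the forests to $V_i\cap V(G)$. Unite them over all components and all $i$ of the same parity. This proves \eqref{eqrec}.

Put $B=2^{2+\sqrt{\ell\log\ell}}$. Starting from $s=r$, apply \eqref{eqrec} with $s'=\max\{s/B,2\}$ until the argument of $f$ is $4$. This takes $m=O(\sqrt{\ell/\log\ell})$ steps, where $(B/2)^m\le rB$. Hence
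\begin{equation}\label{eqf}
f(r)\le\sum_{i<m}(CB\ell^2)^i\cdot CB\ell^5\,r(2/B)^i+(CB\ell^2)^m= r\cdot2^{O(\sqrt{\ell\log\ell})}.
\end{equation}
We pass to multiplicative stretch by the planar case of a known reduction.

\begin{lemma}[{\cite[Lemma 1.7]{CCL23}}]\label{lemred}
Let $X$ be the metric of a planar graph. Suppose that, for every $\eps$, every $Y\subset X$ of diameter $\Delta$ has $\tau(\eps)$ dominating trees of diameter $O(\Delta)$ such that each distance in $Y$ is exceeded by at most $\eps\Delta$ in one of them. Then $X$ has a tree cover of stretch $1+\eps$ and size $O(\tau(\Theta(\eps))\log(1/\eps))$.
\end{lemma}

Given $Y$, put $r=C_0/\eps$, scale so that $\Delta=r$, and take $\rho\in Y$. Then $f(r)$ forests serve all pairs of $Y$. Restrict each forest to $Y$, add the missing points of $Y$ as isolated vertices, and join all components to a new Steiner point by edges of length $r$. The resulting trees dominate $Y$, have diameter $O(\Delta)$, and give additive error $C_0=\eps\Delta$. Theorem~\ref{thm1} now follows from \eqref{eqf} and Lemma~\ref{lemred}.

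\section{Proof of Theorem~\ref{thm3}}\label{secface}
After collecting some tools, we construct a hierarchy of regions along $F$, each with a single gate. We then show that a vertex can reach many gates through few hubs. In the last subsection we assemble the forests.

\subsection{Notation and tools}
We write $\alpha\approx\beta$ if $|\alpha-\beta|=O(1)$, and $\alpha\approx_\sigma\beta$ if $|\alpha-\beta|=O(\sigma)$. For vertices $p_1,\dots,p_k$, the statement
\[
[p_1,\dots,p_k]\qquad\text{means}\qquad d(p_1,p_2)+\dots+d(p_{k-1},p_k)\approx d(p_1,p_k).
\]
It is preserved by reversal and by taking subsequences. If $[p_i,q,p_{i+1}]$ holds, we may also insert $q$ between $p_i$ and $p_{i+1}$. Every argument below uses these rules a bounded number of times. In particular, no constant depends on the depth of the hierarchy.

Attach three leaves to each vertex of $F$ by edges of length zero. Draw $H$ in a closed disc so that exactly these leaves lie on the boundary circle, and name them $o,z_1,\dots,z_n$ in cyclic order. Choose a shortest path $P(p,q)$ for every pair, breaking ties by a tiny generic positive perturbation of the lengths. Subpaths of chosen paths are then chosen paths. Put
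\[
h(p)=d(p,o),\qquad (p|q)=\tfrac12\big(h(p)+h(q)-d(p,q)\big),\qquad \psi^{\pm}(p)=h(p)\pm a(p).
\]

\begin{observation}\label{obs}
(a) Any two of the statements $[p,w,o]$, $[p,w,q]$, $(p|q)\approx(w|q)$ imply the third.

(b) We have $0\le(p|q)\le h(p)$. If $[p,w,o]$ and $[q,w,o]$, then $(p|q)\ge h(w)-O(1)$.

(c) If $[p,w,o]$, then $\psi^e(w)\le\psi^e(p)+O(1)$ for both signs $e$.
\end{observation}
\begin{proof}
Part (a) follows from the identity
\[
2(p|q)-2(w|q)=\big(d(p,w)+d(w,q)-d(p,q)\big)-\big(d(p,w)+h(w)-h(p)\big).
\]
Parts (b) and (c) follow from the triangle inequality.
\end{proof}

The first tool lets the owners of small sets agree on every common element. It is the majority argument of Upfal and Wigderson \cite{UW}.

\begin{lemma}\label{lemsel}
Let $N\ge2$ and $m\ge1$. There is a schedule of $O(m\log N)$ rounds, in each of which every set $A\subset[N]$ with $|A|\le m$ \emph{picks} at most one of its elements, with the following property. Whenever $x\in A\cap A'$, both $A$ and $A'$ pick $x$ in some common round.
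\end{lemma}
\begin{proof}
Put $D=3\lceil\log_2N\rceil$. Take $64mD$ rounds and give each $x\in[N]$ a list of $D$ independent random rounds. Consider $j\le m$ elements. The probability that at least a third of their $jD$ choices repeat an earlier choice is at most $2^{jD}64^{-jD/3}=2^{-jD}$. Since $\sum_{j\ge1}N^j2^{-jD}<1$, we may assume that any $j\le m$ lists together contain at least $2jD/3$ rounds. By Hall's theorem, each $A$ can reserve for every $x\in A$ a set of $2D/3$ rounds from the list of $x$, disjointly. The sets reserved for $x$ by $A$ and by $A'$ intersect.
\end{proof}

The second tool is a form of Gromov's tree approximation \cite{Gro}.

\begin{lemma}\label{lemtree}
Let $\mathcal A$ be a laminar family of nonempty vertex sets with $V(H)\in\mathcal A$, and let $\lambda$ be a function on $V(H)$ with $h\le\lambda\le O(r)$. Put
\[
\eta(A)=\min_{p,q\in A}\tfrac12\big(\lambda(p)+\lambda(q)-d(p,q)\big),
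\]
where $p=q$ is allowed. There is a dominating tree $T$ of diameter $O(r)$ such that $d_T(p,q)\le\lambda(p)+\lambda(q)-2\eta(A)$ whenever $p,q\in A\in\mathcal A$.
\end{lemma}
\begin{proof}
Use the sets as Steiner points. Join $A$ to its parent $A'$ by an edge of length $\eta(A)-\eta(A')\ge0$. Join $p$ to the smallest $A\ni p$ by an edge of length $\lambda(p)-\eta(A)\ge0$. If $A$ is the smallest set containing distinct $p,q$, then $d_T(p,q)=\lambda(p)+\lambda(q)-2\eta(A)\ge d(p,q)$. Larger sets have smaller or equal $\eta$, and $\eta\ge0$.
\end{proof}

The third tool is a version of Thorup's separators and portals \cite{Tho}, in which only a small set of terminals is separated.

\begin{lemma}\label{lemsep}
Let $S$ be $F$ or a single vertex, and put $b(v)=d(v,S)$. Let $\sigma\ge1$, and let $X$ be a set of $r^{O(1)}$ vertices, called terminals. There are disjoint sets of non-terminal vertices, called \emph{cells}, and $r^{O(1)}$ paths, each a shortest path from a vertex to $S$. Every vertex $v$ has a list $\cL(v)$ of $O(\ell)$ of these paths. Vertices of one cell have the same list, and the following holds.
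\begin{enumerate}
\item[(a)] A walk from $u$ to $v$ either stays in one cell or meets a path of $\cL(u)\cap\cL(v)$.
\item[(b)] Fix any constant for $\approx_\sigma$. Each $v$ has $O(\sigma)$ \emph{portals} on each $L\in\cL(v)$. If $p\in L$ and $d(v,p)\approx_\sigma e_1b(v)+e_2b(p)$ for some signs $e_1,e_2$, then some portal $p'$ satisfies $[v,p',p]$. Moreover, $p'$ satisfies the same estimate as $p$, with error larger by at most $1$.
\item[(c)] Each $p\in L$ has a set $\Gamma_L(p)$ of $O(\ell)$ \emph{hubs}. For all $p,p'\in L$, some $c\in\Gamma_L(p)\cap\Gamma_L(p')$ satisfies $[p,c,p']$. There are $r^{O(1)}$ hubs in total.
\end{enumerate}
\end{lemma}
We write $\Hub(v)$ for the union of $\Gamma_L(p)$ over all $L\in\cL(v)$ and all portals $p$ of $v$ on $L$. Thus $|\Hub(v)|=O(\sigma\ell^2)$.
\begin{proof}
(a) A vertex-weighted planar graph with a rooted spanning tree has at most three root paths whose removal leaves components of at most $2/3$ of the total weight \cite{LT,Tho}. Use a shortest path tree from a temporary root joined to $S$ by edges of length zero. Start with $W=V(H)$. If $W$ has no terminals, it is a cell. Otherwise take three paths as above, with unit weights on $X\cap W$, and add them to the lists of all vertices of $W$. Recurse on the components of $H[W]$ minus these paths. The recursion has depth $O(\ell)$. To get (a), consider the smallest $W$ containing the walk.

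(b) For each sign $e$, group the vertices $p\in L$ by $\lfloor d(v,p)-eb(p)\rfloor$. In each group whose value is within $O(\sigma)$ of $b(v)$ or $-b(v)$, take as a portal a vertex $p'$ minimizing $eb(p')$. For $p$ in that group we have $d(p',p)=eb(p)-eb(p')$, so $d(v,p')+d(p',p)\le d(v,p)+1$.

(c) Choose $O(r)$ vertices of $L$ so that every vertex of $L$ is within $1$ of one of them. Arrange them in a balanced search tree according to their order on $L$. Let $\Gamma_L(p)$ consist of a chosen vertex within $1$ of $p$ and its ancestors. The lowest common ancestor of two chosen vertices lies between them on $L$.
\end{proof}

\subsection{The construction}
Let $I=[i,j]$ be an interval with $1\le i<j\le n$. Its \emph{arch} is $P(z_i,z_j)$. Let $D(I)$ be the closed region bounded by the arch and by the arc from $z_i$ to $z_j$ that avoids $o$. Let $U(I)$ be $D(I)$ without the arch. A chosen path cannot leave an arch and return to it. Consequently,
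\begin{equation}\label{eqnest}
\begin{aligned}
&D(J)\subset D(I)\ \text{ and }\ U(J)\subset U(I)&&\text{if }J\subset I,\\
&D(J)\cap U(I)=\emptyset&&\text{if $I$ and $J$ share at most an endpoint.}
\end{aligned}
\end{equation}

We define a rooted tree of intervals, which we call \emph{nodes}.
\begin{itemize}
\item The root is $[1,n]$. Its \emph{gate} is $o$.
\item Let $I=[i,j]$ be a node with $j-i\ge2$, and put $\mu(k)=d(z_i,z_k)-d(z_k,z_j)$ for $k\in I$. If $i\le i'<j'\le j$, the paths $P(z_i,z_{j'})$ and $P(z_{i'},z_j)$ meet, which gives $\mu(i')\le\mu(j')$. This is the usual Monge property of a face. The total increase of $\mu$ is $O(r)$.
\item Split $I$ into at least two and at most $O(r)$ \emph{parts} $[i',j']$, consecutive parts sharing an endpoint, so that each part has $j'=i'+1$ or $\mu(j')-\mu(i')\le1$. This can be done greedily. The parts with $\mu(j')-\mu(i')\le1$ are the children of $I$.
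\item The \emph{gate} $w(J)$ of a child $J=[i',j']$ is a common vertex of $P(z_i,z_{j'})$ and $P(z_{i'},z_j)$. Its \emph{foot} is $z(J)=z_{i'}$, and its \emph{arm} is $P(z(J),w(J))$.
\end{itemize}

\begin{lemma}\label{lemgate}
Let $J$ be a child of $I$. The arm of $J$ lies in $D(I)$. If $p$ lies in $D(J)$ or on the arm, and $q\notin U(I)$, then $d(p,w(J))+d(w(J),q)\le d(p,q)+1$.
\end{lemma}
\begin{proof}
Write $w=w(J)$. The distances from $w$ to $z_i,z_{i'},z_{j'},z_j$ add up to
\[
d(z_i,z_{j'})+d(z_{i'},z_j)\le d(z_i,z_{i'})+d(z_{j'},z_j)+1.
\]
So each of the four routes from $z_{i'}$ or $z_{j'}$ through $w$ to $z_i$ or $z_j$ is within $1$ of being shortest. Consider the walks $z_{i'}\to w\to z_{j'}$ and $z_i\to w\to z_j$ along chosen paths. For $p'$ on the first walk and $q'$ on the second, it follows that $d(p',w)+d(w,q')\le d(p',q')+1$.

By \eqref{eqnest}, both walks lie in $D(I)\setminus U(J)$. Each of them therefore separates $U(J)$ from the complement of $D(I)$ in the disc. If $p\in D(J)$, then $P(p,q)$ meets both walks, and we reroute it through $w$ between the two meeting points. The case $p=z(J)$ implies the claim for every $p$ on the arm.
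\end{proof}

A vertex $u$ \emph{belongs} to a node $I$ if $u\in U(I)$ or $I$ is the root. These nodes form a path from the root, the \emph{chain} of $u$. Applying Lemma~\ref{lemgate} twice with $q=o$ gives
\begin{equation}\label{eqchain}
[u,w(J),w(K),o]\qquad\text{whenever $u$ belongs to $J$ and $K$ is an ancestor of $J$.}
\end{equation}
The error here does not depend on the number of generations between $J$ and $K$.

Each node $I$ gets a set $X(I)$ of $O(r^3)$ terminals. It contains the gates of all nodes two or three generations below $I$. It also contains $O(r)$ vertices from each of the arches of $I$ and of its parts, chosen so that every vertex of these arches is within $1$ of a terminal.

\subsection{Analysis of the gates}
Let $J$ be a node other than the root, and let $Z(J)$ be its arm followed by $P(w(J),o)$. We say that a vertex $q$ is on the \emph{right side} of $J$ if $Z(J)$ meets every walk from $q$ to a leaf $z_k$ preceding $z(J)$. Otherwise $q$ is on the \emph{left side}. In that case, by planarity, $Z(J)$ meets every walk from $q$ to a leaf $z_k$ following $z(J)$.

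\begin{lemma}\label{lemcross}
Let $J\ne J'$ be nodes of the same generation, with gates $y,y'$. Let $q$ be on the same side of both, and suppose that $[z(J),y,q]$, $[z(J'),y',q]$ and $(y|q)\approx(y'|q)$. Then:
\begin{enumerate}
\item[(i)] $(y|y')\ge(y|q)-O(1)$;
\item[(ii)] if $[y,p,q]$ and $[y',p',q]$, then one of $[y,p,o]$, $[y',p',o]$, $[y',p,q]$, $[y,p',q]$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take $p=p'=q$. Let $W$ be $P(y,p)$ followed by $P(p,q)$, and define $W'$ likewise. We look for a vertex $m$ of $W\cup W'$ such that
\begin{equation}\label{eqfour}
[y,m,o],\quad[y',m,o],\quad[y,m,q],\quad[y',m,q].
\end{equation}
The two feet are distinct. By the assumption on sides, after possibly exchanging $J$ and $J'$, the arm of $J$ followed by $W$ meets $Z(J')$ at some vertex $m_0$.

Suppose first that $m_0\in W\cap P(y',o)$, so that $[y,m_0,q]$ and $[y',m_0,o]$. The routes $y\to m_0\to o$ and $y'\to m_0\to q$ then have total length
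\[
d(y,q)+h(y')+O(1)\approx h(y)+d(y',q).
\]
So both are within $O(1)$ of being shortest, and $m=m_0$ works. Otherwise $m_0$ lies on an arm, and there are four possibilities.
\begin{itemize}
\item If $m_0$ is on the arm of $J$ and on $P(y',o)$, then $[m_0,y,o]$, so $[y',y,o]$.
\item If $m_0$ is on $W$ and on the arm of $J'$, then $[m_0,y',q]$, so $[y,y',q]$.
\item Suppose $m_0$ is on both arms and $J,J'$ have the same parent $[i,j]$. The arms are initial pieces of two chosen paths to $z_j$, and these coincide after $m_0$. So one gate lies on the arm of the other node, and $[y,y',o]$ or $[y',y,o]$.
\item Suppose $m_0$ is on both arms and the parents $I,I'$ differ. Then $m_0\in D(I)\cap D(I')$, so $m_0\notin U(I)\cup U(I')$ by \eqref{eqnest}. Lemma~\ref{lemgate}, with both endpoints equal to $m_0$, shows that $y$ and $y'$ are within $1/2$ of $m_0$. So $[y,y',o]$.
\end{itemize}
In each case, Observation~\ref{obs}(a) gives \eqref{eqfour} with $m=y$ or $m=y'$.

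Now Observation~\ref{obs} gives $(y|y')\ge h(m)-O(1)$ and $h(m)\ge(m|q)\approx(y|q)$, which proves (i). For (ii), assume by symmetry that $m\in W$. If $m\in P(y,p)$, then $[m,p,q]$, and hence $[y',p,q]$. If $m\in P(p,q)$, then $[y,p,m]$, and hence $[y,p,o]$.
\end{proof}

A \emph{job} consists of a node $I$, a number $k\in\{2,3\}$ and a pair $(S,\sigma)$. The pair is either $(F,s)$, or $(\{w(I)\},2^i)$ with $1\le2^i\le2s$. For each job we apply Lemma~\ref{lemsep} to $S$, $\sigma$ and $X(I)$, with a large constant in part (b). The \emph{sources} of the job are the nodes $k$ generations below $I$.

A \emph{ticket} of the job consists of a hub $c$, an integer $0\le\gamma\le h(c)$ and a side. A source $J$ with gate $y$ \emph{holds} this ticket if
\[
c\in\Hub(y),\qquad[z(J),y,c],\qquad\gamma=\lfloor(y|c)\rfloor,\qquad c\text{ is on the given side of }J.
\]
The constant in $[z(J),y,c]$ is taken large enough for the next proof. Each source holds $O(\sigma\ell^2)$ tickets of the job.

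\begin{lemma}\label{lemticket}
Fix a job, a vertex $q$ and a set $\cJ$ of sources. Suppose that for every $J\in\cJ$, with $y=w(J)$,
\begin{enumerate}
\item[(R1)] $[z(J),y,q]$ holds;
\item[(R2)] there is a walk from $y$ to $q$ of length $d(y,q)+O(1)$ on which every vertex $p$ satisfies
\begin{equation}\label{eqalign}
d(q,p)\approx_\sigma b(q)\pm b(p)\quad\text{for some choice of the sign;}
\end{equation}
\item[(R3)] $(y|q)$ lies in an interval of length $O(\sigma)$ that does not depend on $J$.
\end{enumerate}
Then there are $O(\sigma\ell^3)$ tickets such that every $J\in\cJ$ holds one of them whose hub $c$ satisfies $[w(J),c,q]$.
\end{lemma}
\begin{proof}
Let $J\in\cJ$ have gate $y$. Say that a pair $(L,p)$ \emph{suits} $J$ if $p\in L\in\cL(y)$, and both $[y,p,q]$ and \eqref{eqalign} hold. The vertex $y$ also satisfies \eqref{eqalign}, so for such a pair
\[
d(y,p)\approx d(q,y)-d(q,p)\approx_\sigma\pm b(y)\pm b(p).
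\]
By Lemma~\ref{lemsep}(b) and (c), some $c\in\Hub(y)\cap\Gamma_L(p)$ satisfies $[y,c,p]$. Then $[z(J),y,c,q]$, so $J$ holds a ticket of the required kind with hub $c$. From $[y,c,q]$ we get
\[
(y|c)\approx(y|q)+h(c)-(c|q).
\]
If $[y,p,o]$ holds, we also get $(y|c)\approx h(c)$. Hence only $O(\ell)$ tickets can arise from $(L,p)$ once we know either the number $\lfloor(y|q)\rfloor$ or the fact that $[y,p,o]$ holds.

The walk in (R2) starts at a terminal, so it meets a path $L_J\in\cL(y)\cap\cL(q)$. Replacing the meeting point by a portal $p_J$ of $q$ gives a pair $(L_J,p_J)$ that suits $J$. There are $O(\sigma\ell)$ such pairs. Thus the sources with $[y,p_J,o]$, for the constant given by Lemma~\ref{lemcross}(ii), need $O(\sigma\ell^2)$ tickets in total.

Divide the other sources into $O(\sigma\ell)$ classes according to $L_J$, $\lfloor(y|q)\rfloor$ and the side of $J$ on which $q$ lies. By Lemma~\ref{lemcross}(ii), for any two sources of a class, the pair of one suits the other. A tournament on $N$ vertices has a dominating set of size at most $\log_2N+1$: repeatedly take a vertex that dominates at least half of those that remain. So each class has $O(\ell)$ pairs such that every member is suited by one of them. The class therefore needs $O(\ell^2)$ tickets.
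\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}
For each demand $u,v$, fix a shortest path $P$ and a vertex $t\in P$ with $a(t)\le s'$. We have $d(u,v)\approx_s a(u)+a(v)$, that is,
\begin{equation}\label{eqprod}
2(u|v)\approx_s\psi^-(u)+\psi^-(v).
\end{equation}
If $[u,p,t]$, then $d(u,p)\ge a(u)-a(p)$ and $d(p,v)\ge a(p)+a(v)-O(s)$, while these two distances add up to $d(u,v)+O(1)$. Therefore
\begin{equation}\label{eqV}
[u,p,t]\quad\Longrightarrow\quad d(u,p)\approx_s a(u)-a(p)\ \text{ and }\ d(v,p)\approx_s a(v)+a(p).
\end{equation}
The same holds with $u$ and $v$ exchanged.

The \emph{node of the demand} is the lowest node $I$ to which both $u$ and $v$ belong. Write $x=w(I)$, and let $I_k(u)$ be the node of the chain of $u$ that lies $k$ generations below $I$, if it exists. Note that $v\notin U(I_1(u))$.

The \emph{color} of a node $K$ consists of its generation modulo $3$ and the number $\lfloor h(w(K))\rfloor$. There are $O(r)$ colors. A node is \emph{active} for $u$ if it is the lowest node of its color in the chain of $u$.

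\medskip\noindent\textbf{Step 1: inactive nodes.}
Apply Lemma~\ref{lemtree} with $\lambda=h$ to the sets of vertices belonging to each node. By \eqref{eqchain} and Observation~\ref{obs}(b), the set of $I$ has $\eta\ge h(x)-O(1)$.

Suppose that $I$ is not active for $u$. Then $u$ belongs to a node $K$, at least three generations below $I$, with $h(w(K))\approx h(x)$. Lemma~\ref{lemgate} gives $[u,w(K),v]$, so $(u|v)\approx(w(K)|v)\le h(x)+O(1)$. Thus this one tree serves the demand. From now on, we assume that $I$ is active for both $u$ and $v$.

\medskip\noindent\textbf{Step 2: special and marked nodes.}
Suppose that $I_3(u)$ exists. We choose a node $J(u)$ and a sign $e(u)$, both depending on the demand. Write $y=w(J(u))$.
\begin{itemize}
\item If $t\in U(I_2(u))$, take $J(u)=I_2(u)$ and $e(u)=+$. Lemma~\ref{lemgate} gives $[t,y,v]$.
\item Otherwise take $J(u)=I_3(u)$ and $e(u)=-$. Lemma~\ref{lemgate} gives $[u,y,t]$.
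\end{itemize}
In both cases $[u,y,v]$ holds, and \eqref{eqchain} and \eqref{eqV} give $h(u)-h(y)\approx d(u,y)\approx_s a(u)+e(u)a(y)$. So, for an absolute constant $C_1$,
\begin{equation}\label{eqpsi}
|\psi^{e(u)}(y)-\psi^-(u)|\le C_1s.
\end{equation}

The next definitions depend only on the vertex $u$. For a sign $e$, let $K^e(u)$ be the highest node $K$ of the chain of $u$ with $\psi^e(w(K))\ge\psi^-(u)-C_1s$, if there is one. A node is \emph{special} for $u$ if it is among the three lowest nodes of the chain, or among the three nearest proper ancestors of $K^+(u)$ or of $K^-(u)$. There are at most nine special nodes. A node $K$ is \emph{marked} for $u$ if it is active for $u$, and either it is special or
\[
|h(w(K))-h(w(K^e(u)))|\le C_2s\quad\text{for some sign }e.
\]
Here $C_2$ is a large absolute constant.

Suppose that the node $I$ of the demand is not special for $u$. Then $I_3(u)$ exists, and by \eqref{eqpsi} the node $K^{e(u)}(u)$ is $J(u)$ or lies above it. Since $I$ is not special, $K^{e(u)}(u)$ is in fact $I$ or lies above $I$. By \eqref{eqchain} and Observation~\ref{obs}(c), the value $\psi^{e(u)}(x)$ lies, up to $O(1)$, between the values at the gates of $K^{e(u)}(u)$ and $J(u)$. Hence
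\begin{equation}\label{eqx}
\psi^{e(u)}(x)\approx_s\psi^-(u).
\end{equation}

We claim that if $I$ is special for neither $u$ nor $v$, then it is marked for one of them. The regions $U(I_2(u))$ and $U(I_2(v))$ are disjoint, so $e(u)$ and $e(v)$ are not both $+$. Let $K$ be the lower of the nodes $K^{e(u)}(u)$ and $K^{e(v)}(v)$, each of which is $I$ or an ancestor of $I$. By Observation~\ref{obs} and \eqref{eqprod},
\begin{align*}
2h(w(K))&\ge\psi^{e(u)}(w(K))+\psi^{e(v)}(w(K))\ge\psi^-(u)+\psi^-(v)-O(s)\\
&\ge2(u|v)-O(s)\ge2h(x)-O(s).
\end{align*}
Also $h(w(K))\le h(x)+O(1)$, and the claim follows.

After exchanging $u$ and $v$ if necessary, every remaining demand is thus of one of two types:
\begin{enumerate}
\item[(A)] $I$ is special for both $u$ and $v$;
\item[(B)] $I$ is not special for $u$ and is marked for $v$.
\end{enumerate}

\medskip\noindent\textbf{Step 3: demands of type (A).}
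We first serve the demands of a fixed node $I$. Apply Lemma~\ref{lemsep} with $S=F$, $\sigma=s$ and $X=X(I)$. Let $Q$ be a shortest path from $t$ to $F$, extended to a leaf $z_j$.

We claim that $P\cup Q$ meets the arch of $I$ or of one of its parts. If not, then $j$ is an interior point of $I$ and of some part $J$. A part with an interior point is a child. The connected set $P\cup Q$ then lies in $U(J)$, contrary to the choice of $I$. So some terminal $\xi$ is within distance $1$ of $P\cup Q$.

Suppose that $\xi$ is within $1$ of $P$, or that $P$ is not contained in a cell. Apply Lemma~\ref{lemsep}(a) to $P$, with a detour to $\xi$ in the first case. We find a vertex $p$ within $1$ of $P$ on a path of $\cL(u)\cap\cL(v)$. By \eqref{eqV} and Lemma~\ref{lemsep}(b), there are portals $p_u,p_v$ with $[u,p_u,p,p_v,v]$. So some $c\in\Hub(u)\cap\Hub(v)$ satisfies $[u,c,v]$. Apply Lemma~\ref{lemsel} to the sets $\Hub(\cdot)$. In each round, join each vertex to a Steiner copy of the hub it picks, by an edge whose length is their distance. These $O(s\ell^3)$ star forests serve all such demands.

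Otherwise $P$ lies in a cell and $\xi$ is within $1$ of $Q$. The walk from $t$ along $Q$ to $\xi$ and back leaves the cell. So it meets a path $L\in\cL(t)$, at a vertex $p$ with $d(t,p)+a(p)\le s'+2\le2s'$. Thus the end of $L$ in $F$ is within $2s'$ of $t$. For each path in the list of a cell, take the $f(2s')$ forests with this end as $\rho$, and restrict them to the cell. Uniting over the cells gives $O(\ell f(2s'))$ forests.

We have served the demands of $I$ with $O(s\ell^3+\ell f(2s'))$ forests. To combine the nodes, note that each vertex has at most nine active special nodes, and their colors are distinct. Apply Lemma~\ref{lemsel} to these sets of colors. In each of the $O(\ell)$ rounds, restrict the forests of $I$ to the vertices that picked $I$, and unite over $I$. All demands of type (A) are served by $O(s\ell^4+\ell^2f(2s'))$ forests.

\medskip\noindent\textbf{Step 4: tickets for demands of type (B).}
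Fix a vertex $v$, a node $I$ marked for $v$, and $k\in\{2,3\}$. Consider the demands $u,v$ of type (B) with node $I$ and $J(u)=I_k(u)$, and let $\cJ$ be the set of their nodes $J(u)$. We apply Lemma~\ref{lemticket} to $\cJ$ in one of two ways. As before, $y=w(J(u))$.

Suppose first that $I_2(v)$ exists and that its gate $q$ has $d(q,x)\le s$. Take $S=\{x\}$, and let $\sigma$ be the least power of two that is at least $\max\{1,d(q,x)\}$. We have $q\in D(I_1(v))$ and $y\in D(I_1(u))$. So \eqref{eqnest} and Lemma~\ref{lemgate} give both (R1) and $[y,q,v]$. Condition (R2) holds for $P(y,q)$ because $d(q,x)\le\sigma$. Condition (R3) holds because $h(x)-O(1)\le(y|q)\le h(q)\le h(x)+\sigma$.

Otherwise take $q=v$, $S=F$ and $\sigma=s$. Again (R1) follows from Lemma~\ref{lemgate}. For (R2), use \eqref{eqV} and the walk $P(y,v)$ if $e(u)=+$, or the walk $P(y,t)$ followed by $P(t,v)$ if $e(u)=-$. By \eqref{eqprod} and \eqref{eqx},
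\[
2(y|v)\approx2(u|v)\approx_s\psi^{e(u)}(x)+\psi^-(v).
\]
The sign $e(u)$ is determined by $k$, so (R3) holds.

Put the resulting $O(\sigma\ell^3)$ tickets on the \emph{list} of $v$. For every demand of type (B), the source $J(u)$ now holds a ticket from the list of $v$ whose hub $c$ satisfies
\begin{equation}\label{eqroute}
[u,y,c,v].
\end{equation}

We claim that the values of $\sigma$, over all nodes marked for $v$, add up to $O(s)$. The special nodes contribute $O(s)$. For the other marked nodes, $h(w(\cdot))$ lies in one of two intervals of length $O(s)$. Fix one interval and a generation modulo $3$, and let $I^1,\dots,I^m$ be the corresponding nodes from top to bottom. Their colors are distinct, so $m=O(s)$. For $j<m$, the grandchild of $I^j$ in the chain of $v$ lies above $I^{j+1}$. By \eqref{eqchain}, its gate is within $h(w(I^{j+1}))-h(w(I^j))+O(1)$ of $w(I^j)$. In both cases above, the value of $\sigma$ for $I^j$ is therefore at most
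\[
2\big(h(w(I^{j+1}))-h(w(I^j))\big)+O(1).
\]
These bounds telescope to $O(s)$, and $I^m$ adds at most $2s$. This proves the claim.

Consequently, every list has $O(s\ell^3)$ tickets. Every source holds $O(s\ell^2)$ tickets over all jobs.

\medskip\noindent\textbf{Step 5: trees for demands of type (B).}
Fix $k$ and a residue modulo $3$. We consider only jobs with this $k$ whose nodes have generation of this residue; there are six such choices.

Number the $r^{O(1)}$ tickets of the jobs at each node. The \emph{name} of a ticket consists of its number and the color of its node, and we write it with $O(\ell)$ bits. The tickets on one list have distinct names, because marked nodes are active. So do the tickets held by one source. Apply Lemma~\ref{lemsel} to these sets of names. We get $O(s\ell^4)$ rounds, in each of which every vertex and every source picks at most one ticket.

We build one tree for each round, each bit position and each bit value, that is, $O(s\ell^5)$ trees. Call a vertex \emph{moved} if it picked a ticket whose name has the given value in the given position. For a moved vertex $p$ whose ticket has hub $c$, put $\lambda(p)=d(p,c)+h(c)$. For other vertices put $\lambda(p)=h(p)$.

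Let $\tau$ be a ticket at a node $I$. Let $A_0(\tau)$ be the set of moved vertices that picked $\tau$. Let $A(\tau)$ consist of $A_0(\tau)$ and all vertices $p$ such that
\begin{itemize}
\item $p$ belongs to a source that picked $\tau$, and
\item $p$ is not moved, or it picked a ticket at a proper descendant of $I$.
\end{itemize}
These sets form a laminar family. Indeed, $A(\tau)$ and $A(\tau')$ are disjoint for distinct tickets at the same node or at incomparable nodes. Suppose that $\tau'$ is at a proper descendant $I'$ of $I$. Then $I'$ is at least three generations below $I$, so it equals or lies below a source $J$ of $I$. The set $A(\tau')$ is contained in $A(\tau)\setminus A_0(\tau)$ if $J$ picked $\tau$, and is disjoint from $A(\tau)$ otherwise. Discard the empty sets, add $V(H)$, and let $T$ be the tree of Lemma~\ref{lemtree}.

For a ticket $\tau$ with hub $c$ and integer $\gamma$, we claim that
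\begin{equation}\label{eqeta}
\eta(A_0(\tau))\ge h(c)\qquad\text{and}\qquad\eta(A(\tau))\ge\gamma-O(1).
\end{equation}
The first bound is the triangle inequality. For the second, put $\hat p=c$ if $p\in A_0(\tau)$. For any other $p\in A(\tau)$, let $\hat p$ be the gate of its source. Then $\lambda(p)\ge d(p,\hat p)+h(\hat p)-1$ in both cases, so it suffices to show $(\hat p|\hat q)\ge\gamma-O(1)$. We have $(c|c)=h(c)\ge\gamma$. The gate $y$ of a source holding $\tau$ has $(y|y)\ge(y|c)\ge\gamma$. For the gates of two different such sources, we apply Lemma~\ref{lemcross}(i) with $q=c$. This proves \eqref{eqeta}.

Finally, take a demand of type (B) and its ticket $\tau$ from \eqref{eqroute}. In some round, both $J(u)$ and $v$ pick $\tau$. Suppose that in this round $u$ picks a ticket with the same name. Since $I$ is active for $u$, that ticket is $\tau$ itself. Then $u,v\in A_0(\tau)$ in one of our trees, and \eqref{eqeta} gives $d_T(u,v)\le d(u,c)+d(c,v)\approx d(u,v)$.

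Otherwise we can choose the bit so that $v$ is moved and $u$ is not. Then $u,v\in A(\tau)$, and
\begin{align*}
d_T(u,v)&\le h(u)+d(v,c)+h(c)-2(y|c)+O(1)\\
&\approx d(u,y)+d(y,c)+d(c,v)\approx d(u,v).
\end{align*}

All demands are now served by $O(s\ell^5+\ell^2f(2s'))$ forests. The additive errors and the diameters of the trees built in this section are $O(1)$ and $O(r)$, with constants that do not involve $C_0$. We take $C_0$ larger than these constants. The forests supplied by $f(2s')$ were only restricted and united, so they keep their guarantees. Theorem~\ref{thm3} is proved.

\section{Lower bounds: proof of Theorem~\ref{thm2}}\label{seclb}
Let $\Theta$ be the set of vectors in $\mathbb Z_{\ge0}^t$ with coordinate sum at most $r$. Put $M=|\Theta|=\binom{r+t}t$, and list the vectors lexicographically as $\theta_1=0,\theta_2,\dots,\theta_M$. Make $\Theta$ a rooted tree: the parent of a nonzero vector is obtained by decreasing its last nonzero coordinate by $1$. Parents precede their children, and all depths are at most $r$.

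For each $i$, at most $t$ vectors after $\theta_i=(x_1,\dots,x_t)$ have their parent among $\theta_1,\dots,\theta_i$. Indeed, such a vector has the form $(x_1,\dots,x_{j-1},x_j+1,0,\dots,0)$. Call these vectors \emph{pending at $i$}.

The vertices of our graph $G$ are the words of length less than $M$ over an alphabet of $M^2$ letters. A word of length $M-i$ has \emph{type} $\theta_i$. Words of type $\theta_1$ are \emph{full}. Join a word $\omega$ to its prefix $\omega'$ if the type of $\omega$ is the parent of the type of $\omega'$. For a word of type $\theta_i$, form a bag from the word and its prefixes whose types are pending at $i$. Arranged along the prefix tree, these bags form a tree decomposition of width at most $t$.

Let $\delta(\omega)\le r$ be the depth of the type of $\omega$. For a full word $v$,
\begin{equation}\label{eqlb}
d(v,\omega)=\delta(\omega)\ \text{ if $\omega$ is a prefix of $v$},\qquad d(v,\omega)\ge\delta(\omega)+2\ \text{ otherwise.}
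\end{equation}
To see this, project a walk from $v$ to $\omega$ to the tree $\Theta$. Its length is at least $\delta(\omega)$ and has the same parity. Equality holds exactly when every step passes to a prefix. In particular, every word is connected to a full word, and every full word to the empty word, so $G$ is connected.

Take a cover by $k$ trees with stretch less than $1+\frac1{2r}$, and suppose that $k(4r+5)<M$. Root each tree and view its edges as segments. For a word $\omega$, consider in each tree the points on the path from $\omega$ to the root that are within $r+1$ of $\omega$ and whose distance from the root is a multiple of $1/4$. Let $N(\omega)$ be the set of these points over all trees. Then $|N(\omega)|\le k(4r+5)<M$.

Let $v$ be a full word and $\omega$ a prefix of $v$, possibly $v$ itself. Some tree $T$ has $d_T(v,\omega)<\delta(\omega)+1/2$. Going up by less than $1/4$ from the lowest common ancestor, we find a point $c=c(v,\omega)\in N(v)\cap N(\omega)$ with
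\[
d_T(v,c)+d_T(c,\omega)<\delta(\omega)+1.
\]
Call $\omega$ \emph{bad} if $c(v,\omega)=c(v,\omega')$ for some full word $v$ extending $\omega$ and some proper prefix $\omega'$ of $\omega$. Call this common point a \emph{witness} for $\omega$.

Two different one-letter extensions $\omega_1,\omega_2$ of a word cannot have the same witness $c$. Otherwise, let $v_1,v_2$ be the corresponding full words. Domination in the tree containing $c$ gives
\[
d(v_1,\omega_2)+d(v_2,\omega_1)\le\sum_{i=1,2}\big(d_T(v_i,c)+d_T(c,\omega_i)\big)<2\delta(\omega_1)+2,
\]
contrary to \eqref{eqlb}. The witnesses of the one-letter extensions of a word lie in the sets $N(\cdot)$ of its prefixes, which together have fewer than $M^2$ points. So every word that is not full has a one-letter extension that is not bad.

Starting from the empty word, we reach a full word $v$ with no bad prefix. The $M$ points $c(v,\omega)\in N(v)$ are then distinct, which contradicts $|N(v)|<M$. Theorem~\ref{thm2} is proved.

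\medskip\noindent\textbf{Remark.}
Suppose that $k$ dominating forests reproduce the distances of $G$ with additive error less than $1$, using only paths through the roots of their components. The argument above then works with $N(\omega)$ the set of roots of the components containing $\omega$, and gives $k\ge M$. For $t=2$ this is $\Omega(r^2)$. So the deep trees of Step~5 cannot be replaced by stars.

\end{document}
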